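\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\I}{\mathrm i}
\newcommand{\Al}{\mathfrak A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sk}{Sk}

\begin{document}

\title{\bf Asymptotics of quantum $6j$-symbols of higher rank\\ and adjoint Reidemeister torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the leading asymptotics of the norm of the quantum $6j$-symbols of every simple Lie algebra of rank $r\geqslant 2$, when all six colors grow with the level $k$ and have a generic limit. The squared norm is asymptotic to $k^{-3r}$ times an explicit multiple of the integral of the adjoint Reidemeister torsion over a moduli space of tetrahedra in the compact group. Outside the types $A_2$, $A_3$ and $B_2$, the only condition on an interior limit is that these tetrahedra be non-degenerate. This is a higher rank counterpart of the Taylor--Woodward formula, with the difference that the leading term does not oscillate. We deduce it from a local limit theorem for the Reshetikhin--Turaev vector of a handlebody, which also gives the asymptotics of the Yokota invariants of all simple polyhedra for every Lie algebra of Coxeter number at least $5$.
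\end{abstract}

\section{Introduction}

The $6j$-symbols of $\mathrm{SU}(2)$ with large colors are governed by the geometry of tetrahedra. Wigner \cite{Wig} predicted that the local average of the square of a classical $6j$-symbol is inversely proportional to the volume of a Euclidean tetrahedron. The oscillating formula behind this average was conjectured by Ponzano and Regge \cite{PR} and proved by Roberts \cite{Ro}. For the quantum $6j$-symbols at level $k$, with colors proportional to $k$, Taylor and Woodward \cite{TW} proved a formula in terms of a spherical tetrahedron. March\'e and Paul \cite{MP} gave another proof using curve operators, and Detcherry \cite{De} extended it to pairings of basis vectors in the $\mathrm{SU}(2)$ topological quantum field theory.

Much less is known in higher rank. There a $6j$-symbol is a tensor on four multiplicity spaces whose dimensions grow with the colors, and the quantity that does not depend on a choice of bases is its norm. For the classical $6j$-symbols of the unitary groups, Alekseev, Christandl and Fraser \cite{ACF} proved that the norm decays exponentially if there is no tetrahedron of Hermitian matrices with the limiting spectra, and that otherwise it has an inverse polynomial lower bound along some sequence of colors. For the quantum $6j$-symbols, the path integral of Witten \cite{Wit} and the half-density quantization of Jeffrey and Weitsman \cite{JW} suggest that the leading coefficient should be given by Reidemeister torsion. To our knowledge, neither this coefficient nor the exponent of $k$ has been established for any group of rank at least two with generic large colors.

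In this paper we compute both, for all simple Lie algebras of rank at least two. The result is Theorem \ref{main3}. It follows from Theorem \ref{main1}, which applies to any trivalent graph whose exterior is a handlebody, together with a rigidity property: in higher rank almost every tetrahedron in the group is determined by the shapes of its faces. This property fails for $\mathrm{SU}(2)$, where a tetrahedron and its mirror image interfere. Theorem \ref{main2} treats other polyhedra.

The proof uses no closed formula for the invariants. We study the vector of the handlebody through the skein operators that annihilate it, as Charles and March\'e \cite{CM} did for knot states of $\mathrm{SU}(2)$. In \cite{An,MP,De} the semiclassical properties of curve operators come from the theory of Toeplitz operators. Here the estimates are derived directly from unitarity and commutator bounds in the manner of Beals \cite{Be}, so that singularities of the moduli spaces cause no difficulty. The positivity argument that discards a null set of interfering points is modeled on Duistermaat and Guillemin \cite{DG}.

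\subsection{Asymptotics for graphs with handlebody exterior}

Let $G$ be a compact, simple, simply connected Lie group, with dimension $n$, rank $r$, center $Z$, maximal torus $T$, Coxeter number $h$ and dual Coxeter number $h^\vee$. We normalize the invariant inner product on $\fg$ so that the shortest nonzero vectors of $Q^\vee=\ker(\exp|_{\ft})$ have squared length $2$. All volumes refer to this inner product. The weight lattice $P\subset \ft$ is the dual of $Q^\vee$, the weight $\mu$ being the character $\exp(y)\mapsto e^{2\pi\I\langle\mu,y\rangle}$. Let $\Phi$ be the set of roots, $Q$ the root lattice and $\rho$ the half sum of the positive roots. Put
$$\Al=\{y\in\ft\ |\ 0<\langle\beta,y\rangle<1\text{ for all }\beta\in\Phi^+\},\qquad \Delta(y)=\prod_{\beta\in\Phi^+}2\sin\pi\langle\beta,y\rangle.$$
The closed alcove $\overline\Al$ parametrizes the conjugacy classes of $G$. For a level $k$ we write $K=k+h^\vee$. The colors of level $k$ are the $\lambda\in P$ with $(\lambda+\rho)/K\in\Al$.

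Let $\Gamma$ be a connected trivalent ribbon graph in a closed oriented $3$-manifold $M$, whose exterior $X$ is a handlebody of genus $g\geqslant2$. Let $E$ be the set of its $3g-3$ edges, which we orient. We call $\lambda\in P^E$ \emph{admissible} if at every vertex the sum of the incoming weights minus the sum of the outgoing weights lies in $Q$. The admissible elements form a lattice $\Lambda$. For a coloring $\lambda$ of level $k$, the Yokota invariant (compare \cite{Yo}) is
$$\mathrm Y_k(\Gamma,\lambda;S)=\sum_{f}\big|\langle M,\Gamma_{\lambda,f}\cup S\rangle_k\big|^2.$$
Here $f$ runs over an orthonormal basis of the tensor product of the multiplicity spaces at the vertices, for the inner products given by theta graphs, and $\langle\ \rangle_k$ is the Reshetikhin--Turaev invariant normalized by $\langle S^3\rangle_k=1$. The invariant vanishes unless $\lambda$ is admissible. The extra argument $S$ is a fixed skein in $X$, and $\sigma_S$ will denote its classical evaluation; see Section \ref{sec:skein}. For instance, $S$ may be a framed link colored by fixed representations, in which case $\sigma_S$ is the product of the traces of the holonomies. If $S$ is empty, then $\sigma_S=1$.

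Let
$$a:\Hom(\pi_1X,G)\cong G^g\to\overline\Al^E$$
record the conjugacy classes of the meridians of the edges. It is smooth over $\Al^E$. For a regular value $\alpha\in\Al^E$ let $F_\alpha=a^{-1}(\alpha)$, and let $\mathcal R_\alpha$ be the quotient by conjugation of the set of points of $F_\alpha$ with stabilizer $Z$. The adjoint Reidemeister torsion of $X$ defines a density $\tau_\alpha$ on $\mathcal R_\alpha$. We call $x\in F_\alpha$ \emph{rigid} if no nontrivial twist of $x|_{\partial X}$ along the meridians extends over $X$. Precise definitions are in Section \ref{sec:tor}.

\begin{theorem}\label{main1}
Let $\lambda^{(k)}$ be admissible colorings of level $k$ such that $(\lambda^{(k)}_e+\rho)/K\to\alpha_e$ for all $e\in E$, where $\alpha\in\Al^E$ is a regular value of $a$. Let $\kappa=\frac12\big(n(3-g)-3r(g-1)\big)$.
\begin{enumerate}[(1)]
\item We have $\mathrm Y_k(\Gamma,\lambda^{(k)};S)=O(K^\kappa)$. If $F_\alpha$ is empty, it is $O(K^{-p})$ for every $p$.
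\item If almost every point of $F_\alpha$ is rigid, then
\begin{equation}\label{formula}
\lim_{k\to\infty}K^{-\kappa}\,\mathrm Y_k(\Gamma,\lambda^{(k)};S)=\frac{\vol(G/Z)^{4-2g}}{\prod_{e\in E}\Delta(\alpha_e)}\int_{\mathcal R_\alpha}|\sigma_S|^2\,\tau_\alpha .
\end{equation}
\end{enumerate}
\end{theorem}

\subsection{Asymptotics of the Yokota invariants of planar graphs}

Suppose that $\Gamma\subset S^2\subset S^3$ is planar and that its dual graph $\Gamma^*$ has no loops or multiple edges. The $1$-skeleton of any simple polyhedron is an example.

\begin{theorem}\label{main2}
Suppose that every non-empty subgraph of $\Gamma^*$ has a vertex of degree at most $h$. Then the image of $a$ has non-empty interior, and there is a nonzero trigonometric polynomial $\mathcal P$ on $\ft^E$ such that every $\alpha\in\Al^E$ with $\mathcal P(\alpha)\neq0$ is a regular value for which \eqref{formula} holds.
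\end{theorem}

By Euler's formula, the hypothesis holds for all such $\Gamma$ when $h\geqslant5$, that is, for all $G$ other than $\mathrm{SU}(2)$, $\mathrm{SU}(3)$, $\mathrm{SU}(4)$ and $\mathrm{Spin}(5)$.

\subsection{Asymptotics of the quantum $6j$-symbols}

Let $\Gamma$ be the tetrahedral graph, with faces numbered $0,1,2,3$. A coloring $\lambda=(\lambda_{ij})_{i<j}$ is admissible if $\lambda_{ij}+\lambda_{jl}-\lambda_{il}\in Q$ for all $i<j<l$. The quantum $6j$-symbol $\{\lambda\}_k$ is the tensor with entries $\langle S^3,\Gamma_{\lambda,f}\rangle_k$, so its Hilbert--Schmidt norm satisfies $\|\{\lambda\}_k\|^2=\mathrm Y_k(\Gamma,\lambda;\emptyset)$.

The points of $F_\alpha$ are the \emph{tetrahedra in $G$ with edge classes $\alpha$}. These are the quadruples $(x_0,\dots,x_3)\in G^4$, up to left translation, with $x_i^{-1}x_j$ conjugate to $\exp\alpha_{ij}$ for $i<j$. We call a tetrahedron \emph{non-degenerate} if $a$ is a submersion at it. The moduli space $\mathcal R_\alpha$ has dimension $2n-6r$.

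\begin{theorem}\label{main3}
Let $r\geqslant2$, and let $\alpha\in\Al^6$ be such that all tetrahedra with edge classes $\alpha$ are non-degenerate. If $G$ is $\mathrm{SU}(3)$, $\mathrm{SU}(4)$ or $\mathrm{Spin}(5)$, assume also that $\alpha$ is not a zero of the polynomial $\mathcal P$ of Theorem \ref{main2}. Then for any admissible colorings with $(\lambda^{(k)}_{ij}+\rho)/K\to\alpha_{ij}$,
$$\big\|\{\lambda^{(k)}\}_k\big\|^2=\frac1{K^{3r}}\Bigg(\frac{1}{\vol(G/Z)^2\prod_{i<j}\Delta(\alpha_{ij})}\int_{\mathcal R_\alpha}\tau_\alpha+o(1)\Bigg).$$
If a tetrahedron with edge classes $\alpha$ exists, the integral is positive. Otherwise the norm decays faster than every power of $K$.
\end{theorem}

\begin{remark}
By \eqref{coarea} below, the leading coefficient equals $|Z|^3\varpi(\alpha)/\prod\Delta(\alpha_{ij})$, where $\varpi$ is the joint density of the edge classes of four independent Haar distributed points of $G$. For $G=\mathrm{SU}(2)=S^3$ this expression is $2\pi^2/\sqrt{\det(\cos l_{ij})}$, where the $l_{ij}$ are the spherical edge lengths. The formula of \cite{TW} is
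$$\{\lambda^{(k)}\}_k\sim\frac{2\pi\cos(\phi(k)+\pi/4)}{K^{3/2}\det(\cos l_{ij})^{1/4}}$$
for an explicit phase $\phi(k)$. Thus the expression that gives only the mean of the square in rank one gives the actual asymptotics in higher rank.
\end{remark}

\begin{remark}
We do not compute individual entries of the tensor or their phases, and we give no rate for the error term. We do not know whether the extra assumption for the three small groups can be removed.
\end{remark}

\section{Preliminaries}

\subsection{Adjoint Reidemeister torsion and twists}\label{sec:tor}

The handlebody $X$ collapses to a wedge of $g$ circles. Its cochain complex twisted by $x=(x_1,\dots,x_g)\in G^g$ is
$$d_x:\fg\to\fg^g,\qquad d_x\xi=(\xi-\Ad_{x_i}\xi)_i.$$
If $x$ has stabilizer $Z$, then $H^1(X;\Ad x)=\operatorname{coker}d_x$ is the tangent space of $G^g/G$. The adjoint torsion is the density
$$\tau(u_1,\dots,u_{(g-1)n})=\big|\det(d_x\xi_1,\dots,d_x\xi_n,\tilde u_1,\dots,\tilde u_{(g-1)n})\big|,$$
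where $(\xi_i)$ is an orthonormal basis of $\fg$, the $\tilde u_i$ are lifts of the $u_i$, and the determinant is taken in an orthonormal basis of $\fg^g$.

For a regular value $\alpha$, dividing $\tau$ by the Lebesgue density of $\ft^E$ by means of $da$ gives the density $\tau_\alpha$ on $\mathcal R_\alpha$. Dividing the Haar probability measure $dx$ of $G^g$ in the same way gives a smooth positive measure $\mu_\alpha$ on $F_\alpha$. Since $d_x$ is the derivative of the orbit map, for every invariant continuous function $b$ we have
\begin{equation}\label{coarea}
\int_{F_\alpha}b\,d\mu_\alpha=\frac{\vol(G/Z)}{\vol(G)^g}\int_{\mathcal R_\alpha}b\,\tau_\alpha,
\end{equation}
provided that almost every point of $F_\alpha$ has stabilizer $Z$.

Let $\Sigma=\partial X$. The meridians $\gamma_e$ of the edges cut $\Sigma$ into pairs of pants, one for each vertex of $\Gamma$. Let $\Sigma^\circ$ be $\Sigma$ minus an open disk disjoint from the meridians, and let
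$$\mathcal M=\Hom(\pi_1\Sigma^\circ,G)/G.$$
Choose free generators of $\pi_1\Sigma^\circ$ of which the first $g$ map to a basis of $\pi_1X$ and the last $g$ map to $1$. Then $\mathcal M=\{(x,x')\in G^g\times G^g\}/G$, and the classes that extend over $X$ form the subset $L=\{x'=1\}$. The map $a$ is defined on all of $\mathcal M$. A \emph{polynomial} on $\mathcal M$ is the restriction of an invariant regular function on $G_{\mathbb C}^{2g}$.

Suppose $y\in\mathcal M$ and $a(y)\in\Al^E$. A frame at a point of $\gamma_e$ in which the holonomy is $\exp a_e(y)$ is unique up to $T$. Hence for $s\in\ft^E$ we can cut the flat bundle along each $\gamma_e$ and reglue it by $\exp s_e$. The result $s\cdot y$ is the \emph{twist} of Goldman \cite{Go}, and $a(s\cdot y)=a(y)$. The dual lattice $\Lambda^*$ consists of the $s$ for which $(\exp s_e)_e$ is the coboundary of a $Z$-valued function on the vertices of $\Gamma$. It acts trivially, so we obtain an action of the torus
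$$\mathbb T=\ft^E/\Lambda^*,\qquad m:=\dim\mathbb T=r|E|.$$
We write $|s|$ for the distance from $s$ to $0$ in $\mathbb T$. Since $\Gamma$ is connected and has $2g-2$ vertices, $\Lambda$ has index $|Z|^{2g-3}$ in $P^E$. Therefore
\begin{equation}\label{volT}
\vol(\mathbb T)^{-1}=|Z|^{2g-3}\,|P/Q^\vee|^{-|E|/2}.
\end{equation}

Let $x\in L$ with $a(x)\in\Al^E$. We call $x$ \emph{regular} if $a:G^g\to\overline\Al^E$ is a submersion at $x$, and \emph{rigid} if $s\cdot x\notin L$ for all $s\in\mathbb T\smallsetminus\{0\}$.

A rigid point has stabilizer $Z$. Indeed, an element $z$ of the stabilizer is a parallel automorphism of the bundle. Applying it over one pair of pants only shows that $x$ is fixed by a twist whose component along some meridian is conjugate to $z^{\pm1}$. Rigidity then forces $z\in Z$.

\begin{lemma}\label{trans}
Let $x\in L$ be regular. There are real polynomials $\phi_0,\dots,\phi_N$ vanishing on $L$, with $\phi_0^{-1}(0)=L$, a neighborhood $O$ of $x$ in $\mathcal M$, and $c,\delta>0$ such that
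\begin{equation}\label{ell}
\sum_j\phi_j(y)^2+\frac1{|s|^2}\sum_j\big(\phi_j(s\cdot y)-\phi_j(y)\big)^2\geqslant c
\end{equation}
for all $y\in O$ and $0<|s|\leqslant\delta$. If $x$ is also rigid, we can arrange that \eqref{ell} holds for all $s\neq0$. In particular, the points that are regular and rigid form an open subset of $L$.
\end{lemma}

\begin{proof}
Let $\phi_0=\sum_i(\dim V-\operatorname{Re}\tr_Vx'_i)$ for a faithful unitary representation $V$.

Fix a nonzero $s\in\ft^E$. The twists $(ts)\cdot x$ are represented by a smooth path of representations of $\pi_1\Sigma$ starting at $(x,1)$. This path is fixed by the stabilizer of $x$, because a parallel automorphism lies in the torus attached to each $\gamma_e$ and so commutes with the regluing. Let $z\in Z^1(\pi_1\Sigma;\Ad x)$ be the derivative of the path, and let $v\in\fg^g$ be the derivative of its component $x'$.

We claim that $v\neq0$. Otherwise $z$ is the restriction of a cocycle on $X$. Since $\Sigma$ bounds $X$, the cup product pairing of $z$ with the restriction of any cocycle $u$ on $X$ then vanishes. By \cite{Go} this pairing equals $\pm\langle s,da(u)\rangle$, which contradicts the regularity of $x$.

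As $v$ is fixed by the stabilizer, it extends to an equivariant map from the orbit of $x$ to $\fg^g$. Approximating this map by a polynomial map and averaging, we obtain an equivariant polynomial map $\theta:G^g\to\fg^g$ with $\langle\theta(x),v\rangle\neq0$. The real polynomial
$$\phi(x,x')=\sum_i\tr\big(\ad\theta_i(x)\circ(\Ad_{x_i'}-1)\big)$$
vanishes on $L$, and its derivative $\partial_s\phi(x)$ along the twist is a nonzero multiple of $\langle\theta(x),v\rangle$. We can therefore choose $\phi_1,\dots,\phi_N$ so that the linear map $s\mapsto(\partial_s\phi_j(x))_j$ is injective.

Each $\phi_j(s\cdot y)$ is a trigonometric polynomial in $s$ with coefficients continuous in $y$. Suppose the left side of \eqref{ell} tends to $0$ along a sequence $(y_i,s_i)\to(x,s)$. If $s=0$, a limit of the directions $s_i/|s_i|$ contradicts the injectivity. If $s\neq0$, then $\phi_0(s\cdot x)=0$, so $x$ is not rigid. This proves both forms of \eqref{ell}. The last statement follows because the left side vanishes when $y$ and $s\cdot y$ both lie in $L$.
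\end{proof}

\subsection{Reshetikhin--Turaev theory}

Let $\mathcal C_k$ be the fusion category of $U_q(\fg)$ at $q=e^{\pi\I/(\mathsf mK)}$, where $\mathsf m\in\{1,2,3\}$ is the ratio of the squared lengths of the long and short roots. It is a unitary modular category \cite{BK,Ki,We,Xu}. Its simple objects are the Weyl modules $V_\lambda$ for the colors of level $k$, and its fusion multiplicities are at most the classical ones. The entries $\mathsf S_{0\lambda}$ of the $S$-matrix and the quantum dimensions are \cite[Section 3.3]{BK}
\begin{equation}\label{Smat}
\mathsf S_{0\lambda}=|P/Q^\vee|^{-1/2}K^{-r/2}\Delta\Big(\frac{\lambda+\rho}K\Big),\qquad d_\lambda=\frac{\mathsf S_{0\lambda}}{\mathsf S_{00}}.
\end{equation}
Macdonald's formula \cite{Ma} reads $\vol(G)=|P/Q^\vee|^{1/2}\prod_{\beta\in\Phi^+}(2\pi\langle\beta,\rho\rangle)^{-1}$. Hence
\begin{equation}\label{S00}
\mathsf S_{00}^{-1}\sim K^{n/2}\vol(G).
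\end{equation}

We use the following properties of the associated unitary topological quantum field theory $\mathrm{RT}_k$; see \cite[Chapter IV]{Tu}. The framing anomaly has modulus one and plays no role. Surfaces with colored marked points are assigned Hilbert spaces, on which homeomorphisms act unitarily. The adjoint of the operator of a cobordism is obtained by reversing the orientations and taking the adjoints of the coupons. We have $\mathrm{RT}_k(S^3)=\mathsf S_{00}$ and $\|\mathrm{RT}_k(X)\|^2=\mathsf S_{00}^{1-g}$.

The Hilbert space $\mathcal V_k$ of $\Sigma$ is an orthogonal sum of subspaces indexed by the admissible colorings of level $k$. Let $\Pi_\lambda$ be the projections. Gluing in a neighborhood of $\Gamma_{\lambda,f}$ defines linear forms on $\mathcal V_k$. They form an orthogonal basis of the dual of the range of $\Pi_\lambda$, and have squared norm $\mathsf S_{00}^{1-g}/\prod_ed_{\lambda_e}$. It follows that
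\begin{equation}\label{YP}
\mathrm Y_k(\Gamma,\lambda;S)=\frac{\mathsf S_{00}^{\,g-3}}{\prod_e\mathsf S_{0\lambda_e}}\cdot\frac{\|\Pi_\lambda\mathrm{RT}_k(X,S)\|^2}{\|\mathrm{RT}_k(X)\|^2}.
\end{equation}

Let $A$ be the $\ft^E$-valued operator that equals $((\lambda_e+\rho)/K)_e$ on the range of $\Pi_\lambda$. The meridian $\gamma_e$ colored by $V_\nu$ acts on $\mathcal V_k$ by $\chi_\nu(\exp(\pm A_e))$, where $\chi_\nu$ is the classical character. We orient the meridians so that the sign is $+$.

\subsection{Skein modules}\label{sec:skein}

Let $R$ be the ring of convergent power series in $\hbar$. Let $\mathcal C_R$ be the ribbon category of tensor products of Weyl modules and their duals over $R$, with $q=e^{\pi\I\hbar/\mathsf m}$. We recall three facts.
\begin{enumerate}[(C1)]
\item Every object is a direct sum of Weyl modules. The morphism spaces are free over $R$, and reduction modulo $\hbar$ gives those of the representation category of $G$. The square of the braiding is $1+2\pi\I\hbar\,\Omega$ modulo $\hbar^2$, where $\Omega$ is the Casimir tensor, acting by $\langle\mu,\nu\rangle$ on the product of highest weight vectors of weights $\mu$ and $\nu$. See \cite{BK}.
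\item For $k$ large, any given finite set of objects and morphisms specializes at $\hbar=1/K$ to $\mathcal C_k$, compatibly with the ribbon structure.
\item The Hermitian forms that define the unitary structure of $\mathcal C_k$ on a fixed object are given, for $k$ large, by a matrix over $R$ which at $\hbar=0$ is the usual invariant inner product. This is how they are constructed in \cite{We}, from the Shapovalov form, the $R$-matrix and a square root of the twist. Thus each morphism of $\mathcal C_R$ has an adjoint in $\mathcal C_R$, which specializes to its adjoint at $\hbar=0$ and at $\hbar=1/K$.
\end{enumerate}

For an oriented $3$-manifold $H$, the skein module $\Sk(H)$ is spanned over $R$ by the $\mathcal C_R$-colored ribbon graphs in $H$, modulo the linear relations that hold in balls. Its elements are called skeins. Setting $\hbar=0$ and contracting the coupons with the holonomies of a flat connection along the strands assigns to a skein $S$ an invariant regular function $\sigma_S$ on $\Hom(\pi_1H,G_{\mathbb C})$.

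\begin{lemma}\label{spin}
If $H$ is a handlebody, then $S\mapsto\sigma_S$ maps onto the invariant regular functions, and its kernel is $\hbar\Sk(H)$.
\end{lemma}

\begin{proof}
View $H$ as a ball with $1$-handles. By (C1), we can fuse the strands in each handle into a single strand colored by a Weyl module, and then evaluate the part of the graph in the ball. So $\Sk(H)$ is spanned by the \emph{spin networks}, which have one strand $V_{\nu_i}$ in each handle and one coupon taken from an $R$-basis of $\Hom(\mathbf 1,\bigotimes_iV_{\nu_i}\otimes V_{\nu_i}^*)$. By the Peter--Weyl theorem, their images form a basis of the invariant regular functions. Both claims follow.
\end{proof}

\section{Asymptotics for graphs with handlebody exterior}

Fix colorings $\lambda^{(k)}$ with limit $\alpha$ as in Theorem \ref{main1}, and put
$$\psi=\frac{\mathrm{RT}_k(X)}{\|\mathrm{RT}_k(X)\|},\qquad\Pi=\Pi_{\lambda^{(k)}},\qquad U_s=\sum_\lambda e^{2\pi\I\langle s,\lambda-\lambda^{(k)}\rangle}\Pi_\lambda\quad(s\in\mathbb T).$$
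Then
\begin{equation}\label{fourier}
\Pi=\frac1{\vol(\mathbb T)}\int_{\mathbb T}U_s\,ds.
\end{equation}
We will show that the main contribution to the matrix coefficients of this integral comes from $|s|=O(1/K)$. We suppress the index $k$, and identities and estimates for sequences are understood to hold for large $k$.

\subsection{Skein operators and their symbols}

Let $\mathcal B$ be the $C^*$-algebra of bounded sequences of operators on the spaces $\mathcal V_k$, and let $\mathcal B_0$ be the ideal of sequences tending to $0$ in norm. By (C2), a skein $S$ in the handlebody $\Sigma^\circ\times[0,1]$ defines a sequence of operators $\widehat S$. Let $\mathcal A$ be the algebra of these sequences.

\begin{lemma}\label{calc}
\begin{enumerate}[(1)]
\item $\mathcal A$ is a $*$-subalgebra of $\mathcal B$. If $\sigma_S=0$, then $K\widehat S\in\mathcal A$. In particular $K[\mathcal A,\mathcal A]\subset\mathcal A$.
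\item There is a unital $*$-homomorphism $C(\mathcal M)\to\mathcal B/\mathcal B_0$ sending $\sigma_S$ to the class of $\widehat S$. If it sends $b$ to the class of $B$, we say that $B$ has \emph{symbol} $b$.
\item If $B$ has symbol $b$, then $\langle B\psi,\psi\rangle\to\int_{G^g}b(x,1)\,dx$.
\item For every real polynomial $\phi$ vanishing on $L$, there is a skein $S$ with $\sigma_S=\phi$, $\widehat S\psi=0$ and $K(\widehat S-\widehat S^*)\in\mathcal A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Slice a ribbon graph in $\Sigma^\circ\times[0,1]$ into layers, each of which is either a framed surface braid or contains a single coupon, cup or cap. The braids act unitarily. Inserting a morphism $f$ is a $*$-functor to Hilbert spaces, so it gives an operator of norm at most $\|f\|$. By (C3) this norm is bounded in $k$. Hence $\mathcal A\subset\mathcal B$. Also by (C3), $\widehat S^*$ is the operator of a skein whose classical evaluation on $\mathcal M$ is $\overline{\sigma_S}$. The remaining statements follow from Lemma \ref{spin}, as $\sigma$ is multiplicative.

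(2) By (1), the closure of the image of $\mathcal A$ in $\mathcal B/\mathcal B_0$ is a commutative $C^*$-algebra, and the class of $\widehat S$ depends only on $\sigma_S$. A character of this algebra is therefore given on polynomials by evaluation at a homomorphism $y:\pi_1\Sigma^\circ\to G_{\mathbb C}$ with closed orbit. Such a homomorphism is completely reducible.

Every free homotopy class of loops is represented by a knot composed of one cup, a surface braid and one cap. When it is colored by $V_\nu$, its operator has norm at most $d_\nu$. Thus $|\chi_\nu(y(\gamma))|\leqslant\dim V_\nu$ for all $\gamma$ and $\nu$. In a faithful representation, the image of $y$ spans a semisimple algebra, on which the trace form is non-degenerate. Since the traces are bounded, the image is bounded, and so it is conjugate into $G$.

It follows that the class of $\widehat S$ has norm at most $\sup_{\mathcal M}|\sigma_S|$. Polynomials are dense in $C(\mathcal M)$, which proves (2).

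(3) By density we may take $B=\widehat S$. Push $S$ into $X$ and expand it in spin networks. In the double of $X$, a non-empty spin network meets some sphere in a single strand with a nontrivial simple color, so its invariant vanishes. Hence $\langle\widehat S\psi,\psi\rangle$ is the coefficient of the empty network at $\hbar=1/K$. At $\hbar=0$ this coefficient is $\int\sigma_S(x,1)\,dx$, by Schur orthogonality.

(4) Choose $S_0$ with $\sigma_{S_0}=\phi$. By Lemma \ref{spin}, its image in $\Sk(X)$ is divisible by $\hbar$. Every graph in $X$ can be isotoped into a collar of $\Sigma^\circ$, so this image equals the image of $\hbar S_1$ for some skein $S_1$ in $\Sigma^\circ\times[0,1]$. Take $S=S_0-\hbar S_1$. The last property follows from (1), because $\phi$ is real.
\end{proof}

Approximation by characters shows that $u(A)$ has symbol $u\circ a$ for every continuous function $u$ on $\overline\Al^E$. Let $\mathcal D$ be the algebra of sequences $u(1/K,A)$ with $u\in C_c^\infty(\mathbb R\times\Al^E)$, and let $\mathcal J$ be the linear span of $\mathcal A\mathcal D$. Every element of $\mathcal J$ has a symbol with compact support in $a^{-1}(\Al^E)$, and we always use such a symbol.

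\begin{lemma}\label{egorov}
\begin{enumerate}[(1)]
\item $\mathcal J$ is a $*$-algebra and an $\mathcal A$-bimodule, and $K[\mathcal J,\mathcal J+\mathcal A]\subset\mathcal J$.
\item Every $J\in\mathcal J$ is a finite sum of elements $J_\beta\in\mathcal J$, $\beta\in\Lambda$, with $U_sJ_\beta U_s^*=e^{2\pi\I\langle s,\beta\rangle}J_\beta$.
\item For $u\in C_c^\infty(\Al^E)$, the sequence $U_su(A)\widehat SU_s^*$ has symbol $y\mapsto u(a(y))\,\sigma_S(s\cdot y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a skein $S$ put $\widehat S_\beta=\sum_\lambda\Pi_{\lambda+\beta}\widehat S\Pi_\lambda$. On $a^{-1}(\Al^E)$ write
$$\sigma_S(s\cdot y)=\sum_\beta e^{2\pi\I\langle s,\beta\rangle}\sigma_{S,\beta}(y).$$
Both $\widehat S_\beta$ and $\sigma_{S,\beta}$ vanish for $\beta$ outside a finite set $\Theta$ independent of $k$. For $\widehat S_\beta$, this holds because fusing $V_{\lambda_e}$ with the strands of $S$ that cross $\gamma_e$ changes $\lambda_e$ by a weight of their tensor product. With $\hbar=1/K$, for every function $v$ we have
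\begin{equation}\label{shift}
v(A)\widehat S_\beta=\widehat S_\beta\, v(A+\hbar\beta).
\end{equation}

We next compute the commutator with a meridian; this is the usual relation between skein algebras and the Goldman bracket \cite{Tu2}. Let $W$ be $\gamma_e$ colored by $V_\nu$, and let $w(t)=\chi_\nu(\exp t_e)$ for $t\in\ft^E$. Change the crossings of $W$ with $S$ one at a time. By (C1), $[W,S]=\hbar S'$, where $\sigma_{S'}$ is the signed sum, over the crossings, of the evaluation of $S$ with
$$2\pi\I\,\tr_{V_\nu}\big((\exp a_e\otimes1)\Omega\big)$$
inserted at the crossing. The root components of $\Omega$ do not contribute to this partial trace. On a vector of weight $\mu$ it acts by
$$2\pi\I\sum_\omega e^{2\pi\I\langle\omega,a_e\rangle}\langle\omega,\mu\rangle,$$
where $\omega$ runs over the weights of $V_\nu$. This is the derivative of $\chi_\nu\circ\exp$ at $a_e$ in the direction $\mu$. On the same vector the twist acts by $e^{\pm2\pi\I\langle s_e,\mu\rangle}$, according to the sign of the crossing. So, for one of the two possible conventions for the direction of the twists, which we now adopt,
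\begin{equation}\label{poisson}
\sigma_{S',\beta}=\sigma_{S,\beta}\cdot dw_a(\beta).
\end{equation}

From the real and imaginary parts of the fundamental characters of the meridians, choose a map $\mathbf w=(w_1,\dots,w_m):\ft^E\to\mathbb R^m$ that is a local diffeomorphism on $\Al^E$. This is possible because the Jacobian of the fundamental characters is a nonzero multiple of $\Delta$. Put
$$\delta_j=K[w_j(A),\,\cdot\,],\qquad c_\beta(\hbar,t)=\frac{\mathbf w(t+\hbar\beta)-\mathbf w(t)}{\hbar}.$$
For every multi-index $p$, \eqref{shift} gives $\delta^p\widehat S=\sum_\beta\widehat S_\beta\,c_\beta(\hbar,A)^p$. This sequence lies in $\mathcal A$, and by \eqref{poisson} its symbol equals $\sum_\beta\sigma_{S,\beta}\,c_\beta(0,a)^p$ on $a^{-1}(\Al^E)$.

For small $\hbar$ and $t$ in a compact subset of $\Al^E$, the vectors $c_\beta(\hbar,t)$, $\beta\in\Theta$, are distinct. Hence the interpolation polynomial
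$$\prod_{\beta'\in\Theta\smallsetminus\{\beta\}}\frac{\langle z-c_{\beta'},c_\beta-c_{\beta'}\rangle}{|c_\beta-c_{\beta'}|^2}=\sum_pl_p(\hbar,t)\,z^p$$
has smooth coefficients. For $u\in C_c^\infty(\mathbb R\times\Al^E)$ we conclude that
$$\widehat S_\beta\,u(\hbar,A)=\sum_p(\delta^p\widehat S)\,(l_pu)(\hbar,A)$$
lies in $\mathcal J$ and has symbol $\sigma_{S,\beta}\,u(0,a)$. Together with \eqref{shift}, this gives (2) and (3). It also gives $\mathcal D\mathcal A\subset\mathcal J$ and
$$K[u(\hbar,A),\widehat S]=\sum_\beta\widehat S_\beta\,\frac{u(\hbar,A+\hbar\beta)-u(\hbar,A)}\hbar\in\mathcal J.$$
Now (1) follows from Lemma \ref{calc}(1) and the Leibniz rule.
\end{proof}

\subsection{Localization}

Let $(B_s)$ be a family in $\mathcal B$ indexed by a subset of $\mathbb T$. We call it \emph{tame} if for all $p\geqslant0$ and $J_1,\dots,J_p\in\mathcal J$,
$$\big\|[J_1,[J_2,\dots[J_p,B_s]\dots]]\big\|=O(K^{-p})\quad\text{uniformly in }s.$$
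We call it \emph{negligible} if $\|B_s\|=O(K^{-p})$ uniformly in $s$ for every $p$.

Tame families form a $*$-algebra that is stable under $K[J,\cdot\,]$ for $J\in\mathcal J$. By Lemma \ref{egorov}(1), this algebra contains the linear combinations of finitely many elements of $\mathcal J+\mathcal A$ with bounded coefficients. By Lemma \ref{egorov}(2), it is stable under $B_s\mapsto U_sB_sU_s^*$. If a tame family has uniformly bounded inverses, then these form a tame family, since $[J,B^{-1}]=-B^{-1}[J,B]B^{-1}$.

Let $D\in\mathcal J$ be self-adjoint. We say that a tame family is \emph{localized by $D$} if $f(D)B_s$ and $B_sf(D)$ are negligible for every $f\in C_c^\infty((-\infty,\frac12))$.

\begin{lemma}\label{loc}
For every $f\in C_c^\infty(\mathbb R)$, the sequence $f(D)$ is tame. The families localized by $D$ form a two-sided $*$-ideal in the tame families, which is stable under $K[J,\cdot\,]$ for $J\in\mathcal J$.
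\end{lemma}

\begin{proof}
Iterating the formula
$$K[J,e^{\I tD}]=\I\int_0^te^{\I t'D}K[J,D]\,e^{\I(t-t')D}\,dt'$$
shows that the $p$-fold commutators of $e^{\I tD}$ with elements of $\mathcal J$ are $O(K^{-p}(1+|t|)^p)$. By Fourier inversion, $f(D)$ is tame.

Suppose $f,f_1\in C_c^\infty(\mathbb R)$ have disjoint supports. Then $f(y)f_1(y')(y-y')^{-p}$ is the Fourier transform of a Schwartz function $\zeta(t,t')$. For a tame family we get
$$f(D)B_sf_1(D)=\iint\zeta(t,t')\,e^{\I tD}(\ad D)^p(B_s)\,e^{\I t'D}\,dt\,dt'=O(K^{-p}).$$
Since $D$ is bounded, $f_1$ need not have compact support.

Now let $B_s$ be tame, $C_s$ localized and $f\in C_c^\infty((-\infty,\frac12))$. Choose $f_2\in C_c^\infty((-\infty,\frac12))$ equal to $1$ near the support of $f$. Both terms of
$$f(D)B_sC_s=f(D)B_s\,f_2(D)C_s+f(D)B_s(1-f_2(D))\,C_s$$
are negligible, and so is $B_sC_sf(D)$. Taking adjoints gives the other half of the ideal property. Finally, $K[J,C_s]$ is tame, and it is localized because $K$ times a negligible family is negligible.
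\end{proof}

\subsection{Proof of Theorem \ref{main1}}

The proof rests on Lemmas \ref{nonstat} and \ref{limit}. In both, $D\in\mathcal J$ is self-adjoint with real symbol $\sigma_D$, and $\mathcal K=\{\sigma_D\geqslant\frac14\}$. This is a compact subset of $a^{-1}(\Al^E)$.

\begin{lemma}\label{nonstat}
Suppose that all points of $L\cap\mathcal K$ are regular. There is $\delta>0$ such that for every family $(B_s)$ localized by $D$ and every $p$,
\begin{equation}\label{decay}
|\langle B_sU_s\psi,\psi\rangle|\leqslant C_p(1+K|s|)^{-p}\qquad\text{for }|s|\leqslant\delta.
\end{equation}
If all points of $L\cap\mathcal K$ are also rigid, we may take $\delta=\infty$. If $L\cap\mathcal K$ is empty, then $\|B_s\psi\|=O(K^{-p})$ for every $p$.
\end{lemma}

\begin{proof}
Cover $L\cap\mathcal K$ by finitely many of the neighborhoods of Lemma \ref{trans}. On the rest of $\mathcal K$, the function $\phi_0^2$ is bounded below. We thus obtain real polynomials $\phi_j$ vanishing on $L$, and $c,\delta>0$, such that \eqref{ell} holds for $y\in\mathcal K$ and $0<|s|\leqslant\delta$. In the rigid case $\delta=\infty$.

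Choose skeins $S_j$ for the $\phi_j$ by Lemma \ref{calc}(4), and a real $u\in C_c^\infty(\Al^E)$ equal to $1$ on $a(\mathcal K)$. Put
$$N_j=u(A)\widehat S_j,\qquad N_{j,s}=\frac{U_sN_jU_s^*-N_j}{|s|}.$$
Then $N_j\psi=0$, and both $N_j$ and $K(N_j-N_j^*)$ lie in $\mathcal J$. By Lemma \ref{egorov}(2), the $N_{j,s}$ are combinations of finitely many elements of $\mathcal J$ with bounded coefficients.

Choose a non-negative $f\in C_c^\infty((-\infty,\frac12))$ with $f\circ\sigma_D=1$ outside $\mathcal K$, and let
$$M_s=\sum_j\big(N_j^*N_j+N_{j,s}^*N_{j,s}\big)+f(D).$$
By Lemma \ref{egorov}(3) and \eqref{ell}, each $M_s$ has a symbol bounded below by $c'=\min(c,1)$. Thus for each $s$ the lower limit of its smallest eigenvalue is at least $c'$. The family $(M_s)$ is bounded in a finite dimensional subspace of $\mathcal B$, so it is precompact. Hence $M_s\geqslant c'/2$ for all large $k$, uniformly in $s$, and $(M_s^{-1})$ is tame.

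Write $I_s(B)=\langle BU_s\psi,\psi\rangle$. The equation $N_j\psi=0$ gives $I_s(N_j^*B)=0$ and $I_s(BU_sN_jU_s^*)=0$ for every $B$. Consequently, with
$$\partial_jB=K[B,N_j]+K(N_j-N_j^*)B,$$
we have
$$I_s(BN_j)=\frac{I_s(\partial_jB)}K,\qquad I_s(BN_{j,s})=-\frac{I_s(\partial_jB)}{K|s|}.$$
The family $C_s=B_sM_s^{-1}$ is localized by $D$. Writing $B_s=C_sM_s$, we get
$$I_s(B_s)=\frac1{K|s|}\,I_s\Big(\sum_j\partial_j\big(|s|\,C_sN_j^*-C_sN_{j,s}^*\big)\Big)+I_s\big(C_sf(D)\big).$$
The family $C_sf(D)$ is negligible, and the sum over $j$ is again localized by Lemma \ref{loc}. Iterating $p$ times gives the bound $O((K|s|)^{-p})$. Since $I_s(B_s)$ is also bounded, \eqref{decay} follows.

If $L\cap\mathcal K$ is empty, then $M=N_0^*N_0+f(D)$ already has a positive symbol. In this case $B_s\psi=B_sM^{-1}f(D)\psi$, and $B_sM^{-1}f(D)$ is negligible.
\end{proof}

Fix $\chi\in C_c^\infty((\frac12,\infty))$ with $0\leqslant\chi\leqslant1$ and $\chi=1$ on $[\frac34,\frac54]$. Then $\chi(D)$ is localized by $D$ and has symbol $\chi(\sigma_D)$.

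\begin{lemma}\label{limit}
Let $D$ and $\delta$ be as in Lemma \ref{nonstat}, and let $w\in C(\mathbb T)$ be supported in $\{|s|\leqslant\delta\}$. If $B$ and $B'$ are tame sequences with symbols $b$ and $b'$, then
$$\lim_{k\to\infty}K^m\int_{\mathbb T}w(s)\,\big\langle U_sB\psi,\chi(D)B'\psi\big\rangle\,ds=w(0)\int_{F_\alpha}b\,\overline{b'}\,\chi(\sigma_D)\,d\mu_\alpha.$$
\end{lemma}

\begin{proof}
The inner product equals $\langle B_sU_s\psi,\psi\rangle$ for the localized family $B_s=B'^*\chi(D)U_sBU_s^*$. Substitute $s=t/K$. By \eqref{decay}, the integrand is bounded by $C(1+|t|)^{-m-1}$.

For fixed $t\in\ft^E$, the sequence $U_{t/K}$ has symbol $e^{2\pi\I\langle t,a-\alpha\rangle}$. By Lemma \ref{calc}(3) and dominated convergence, the limit equals
$$w(0)\int_{\ft^E}\bigg(\int_{G^g}b\,\overline{b'}\,\chi(\sigma_D)\,e^{2\pi\I\langle t,a(x)-\alpha\rangle}\,dx\bigg)dt.$$
The function $b\,\overline{b'}\chi(\sigma_D)$ on $G^g$ is supported where $a$ is a submersion. So its push-forward under $a$ has a continuous, compactly supported density. The bound above shows that the Fourier transform of this density is integrable. Fourier inversion at $\alpha$ gives the result.
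\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Isotope $S$ into a collar of $\Sigma^\circ$, so that $\mathrm{RT}_k(X,S)=\widehat S\,\mathrm{RT}_k(X)$. By \eqref{Smat}, \eqref{S00} and \eqref{YP},
\begin{equation}\label{reduce}
K^{-\kappa}\,\mathrm Y_k(\Gamma,\lambda^{(k)};S)=\frac{\vol(G)^{3-g}\,|P/Q^\vee|^{|E|/2}}{\prod_e\Delta(\alpha_e)}\,K^m\|\Pi\widehat S\psi\|^2\,\big(1+o(1)\big).
\end{equation}

(1) The regular values of $a$ form an open subset of $\Al^E$. Choose a real smooth function $u_0$ with compact support in this set and equal to $1$ near $\alpha$. Let $D_0=u_0(A)$. Then $\Pi=\Pi\chi(D_0)$, and Lemma \ref{nonstat} applies to $D_0$ with some $\delta>0$.

Choose an even smooth function $v\geqslant0$ on $\mathbb T$, with integral $1$ and support in $\{|s|\leqslant\delta/2\}$, and let $w=v*v$. The Fourier coefficients of $w$ are non-negative and its integral is $1$. Therefore
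$$\Pi\leqslant\int_{\mathbb T}w(s)U_s\,ds.$$
Evaluate this inequality on $\chi(D_0)B\psi$ and apply Lemma \ref{limit}. For every tame $B$ with symbol $b$, we obtain
\begin{equation}\label{upper}
\limsup_{k\to\infty}K^m\|\Pi B\psi\|^2\leqslant w(0)\int_{F_\alpha}|b|^2\,d\mu_\alpha,
\end{equation}
where $w(0)$ does not depend on $B$. Taking $B=\widehat S$ gives the first claim. If $F_\alpha$ is empty, we choose $u_0$ supported outside the image of $a$, and apply the last statement of Lemma \ref{nonstat} to $\chi(D_0)\widehat S$.

(2) Let $\epsilon>0$. Choose a compact invariant set $F'\subset F_\alpha$ of rigid points with $\mu_\alpha(F_\alpha\smallsetminus F')<\epsilon$. By Lemma \ref{trans}, its image in $\mathcal M$ has an open neighborhood $O$, relatively compact in $a^{-1}(\Al^E)$, such that all points of $O\cap L$ are regular and rigid.

Take a real continuous function that is supported in $O$ and equals $1$ on $F'$. Approximating it by a polynomial and multiplying on both sides by a cutoff function of $A$, we find a self-adjoint $D_1\in\mathcal J$ whose symbol is within $\frac18$ of this function. Lemma \ref{nonstat} applies to $D_1$ with $\delta=\infty$, and $\chi_1=\chi(\sigma_{D_1})$ equals $1$ on $F'$.

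Write $\varphi=\widehat S\psi$, $\varphi_1=\chi(D_1)\varphi$ and $\varphi_2=\varphi-\varphi_1$. Then
$$\|\Pi\varphi\|^2=\langle\Pi\varphi,\varphi_1\rangle+\overline{\langle\Pi\varphi_2,\varphi_1\rangle}+\|\Pi\varphi_2\|^2.$$
By \eqref{fourier} and Lemma \ref{limit}, the sum of the first two terms, multiplied by $K^m$, tends to
$$\frac1{\vol(\mathbb T)}\int_{F_\alpha}|\sigma_S|^2\big(1-(1-\chi_1)^2\big)\,d\mu_\alpha.$$
By \eqref{upper}, $\limsup K^m\|\Pi\varphi_2\|^2\leqslant w(0)\,\epsilon\sup|\sigma_S|^2$. Letting $\epsilon\to0$, we get
$$\lim_{k\to\infty}K^m\|\Pi\widehat S\psi\|^2=\frac1{\vol(\mathbb T)}\int_{F_\alpha}|\sigma_S|^2\,d\mu_\alpha.$$
Rigid points have stabilizer $Z$, so \eqref{coarea} applies. Substituting it and \eqref{volT} into \eqref{reduce} produces the constant
$$\vol(G)^{3-g}\,|Z|^{2g-3}\,\frac{\vol(G/Z)}{\vol(G)^g}=\vol(G/Z)^{4-2g},$$
which proves \eqref{formula}.
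\end{proof}

\section{Asymptotics of the Yokota invariants of planar graphs}

\subsection{Flat connections on the exterior of a planar graph}

Let $\Gamma\subset S^2$ be planar. Its exterior $X$ is the union of an upper and a lower ball, glued along one disk for each face. We trivialize a flat bundle over both balls. It is then described by elements $x_f\in G$ indexed by the faces, and $\Hom(\pi_1X,G)$ is the set of these tuples up to a common left translation. Based in the upper ball, the meridian of an edge $e$ has holonomy $c_e=x_f^{-1}x_{f'}$, where $f$ and $f'$ are the adjacent faces in the order determined by the orientation of $e$.

Suppose $a(x)\in\Al^E$. The centralizer of $c_e$ is then a maximal torus $T_e$, with Lie algebra $\ft_e$. In the next lemma the edges of each face are taken in cyclic order, and the signs compare their orientations with that of the face.

\begin{lemma}\label{planar}
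\begin{enumerate}[(1)]
\item The point $x$ is regular if and only if the equations $\sum_{e\subset\partial f}\pm\zeta_e=0$ for all faces $f$, with $\zeta_e\in\ft_e$, have only the zero solution.
\item The point $x$ is rigid if and only if every solution of
\begin{equation}\label{face}
\prod_{e\subset\partial f}t_e^{\pm1}=1\quad\text{for all faces }f,\qquad t_e\in T_e,
\end{equation}
has all $t_e$ in $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s\in\ft^E$, and let $\zeta_e\in\ft_e$ correspond to $s_e$ under a conjugation that takes $\exp a_e$ to $c_e$. Under the variation $x_f\exp(\epsilon\xi_f)$, the derivative of $\langle s,a\rangle$ is $\sum_e\langle\zeta_e,\xi_{f'}-\xi_f\rangle$. This gives (1).

A flat bundle on $\Sigma$ extends over $X$ if and only if it has trivial holonomy along the boundary of every face disk. We push these curves into the upper half of $\Sigma$, where $x$ is trivialized. The holonomies of $s\cdot x$ along them are then the products in \eqref{face} with $t_e=\exp\zeta_e$, up to an overall sign of $s$. A solution with values in $Z$ is a cellular cocycle on $S^2$, hence a coboundary, and so it corresponds to $s\in\Lambda^*$. This gives (2).
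\end{proof}

\subsection{Proof of Theorem \ref{main2}}

For $t\in G$, let $\fz(t)$ be the fixed subalgebra of $\Ad_t$ and let $\ell(t)$ be the dimension of its center. For $t\in T$, let $\Phi(t)$ be the set of roots that are trivial on $t$. Then
$$\dim\fz(t)^\perp=|\Phi\smallsetminus\Phi(t)|,\qquad \ell(t)=\dim\Phi(t)^\perp.$$
If $t$ varies smoothly in $T$ with $\Phi(t)$ constant, its derivative lies in $\Phi(t)^\perp$.

We will use the following consequence of semialgebraic choice and generic smoothness \cite{BCR}. If a semialgebraic system of conditions has a solution for a set of parameters of positive measure in a semialgebraic manifold, then it has a smooth family of solutions over some non-empty open set.

\begin{lemma}\label{tori}
Let $1\leqslant d\leqslant h$. For almost every $d$-tuple of maximal tori $T_1,\dots,T_d$, the following hold.
\begin{enumerate}[(1)]
\item If $t_i\in T_i$ and $t_1\cdots t_d\in Z$, then all $t_i$ lie in $Z$.
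\item The sum of the Lie algebras of the $T_i$ is direct.
\end{enumerate}
\end{lemma}

\begin{proof}
The quadratic form $\sum_{\beta\in\Phi}\langle\beta,v\rangle^2/|\beta|^2$ on $\ft$ is Weyl invariant and has trace $|\Phi|=hr$. So it equals $h|v|^2$. Taking its trace on $\Phi(t)^\perp$ gives
\begin{equation}\label{hl}
\dim\fz(t)^\perp\geqslant h\,\ell(t).
\end{equation}
Equality requires every root outside $\Phi(t)$ to be orthogonal to $\Phi(t)$. Since $\Phi$ is irreducible, this happens only if $\Phi(t)=\emptyset$ or $t\in Z$.

Suppose that (1) fails on a set of positive measure. Write $T_i=g_iTg_i^{-1}$ and $t_i=g_i\bar t_ig_i^{-1}$. Over some open subset of $(G/T)^d$ there is a smooth family of solutions, not all central, with each $\Phi(\bar t_i)$ constant. We may assume that the $T_i$ are pairwise distinct there.

Let $p_i=t_1\cdots t_{i-1}$. Differentiating the relation along $\exp(\epsilon\xi_i)g_i$, for arbitrary $\xi_i\in\fg$, gives
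$$\sum_i\Ad_{p_i}(1-\Ad_{t_i})\xi_i\ \in\ \sum_i\Ad_{p_ig_i}\Phi(\bar t_i)^\perp.$$
A vector $\eta$ is orthogonal to all values of the left side if and only if $\Ad_{p_i}^{-1}\eta\in\fz(t_i)$ for all $i$. By induction on $i$, this means that $\eta\in\fz:=\bigcap_i\fz(t_i)$. Choose $j$ with $\ell(t_j)$ maximal. Then
$$h\,\ell(t_j)\leqslant\dim\fz(t_j)^\perp\leqslant\dim\fz^\perp\leqslant\sum_i\ell(t_i)\leqslant d\,\ell(t_j)\leqslant h\,\ell(t_j),$$
so equality holds throughout. If $t_j$ is central, then $\fz=\fg$ and all $t_i$ are central, contrary to our assumption. Otherwise $\ell(t_j)=r$. Then $d=h\geqslant2$, every $\fz(t_i)$ is the Lie algebra of $T_i$, and $\dim\fz=r$. So the tori coincide, which is again a contradiction.

For (2), apply the same argument to a nontrivial relation $\zeta_1+\dots+\zeta_d=0$, with $\ad\zeta_i$ in place of $1-\Ad_{t_i}$ and with $p_i=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
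Since $\Gamma^*$ has no loops or multiple edges, the holonomies $c_e$ of the edges of a given face are independent and Haar distributed. So for almost every $x$, the conclusions of Lemma \ref{tori} hold for every ordered set of at most $h$ edges of a common face.

For such an $x$, suppose that \eqref{face} has a solution with some $t_e\notin Z$. The edges with $t_e\notin Z$ span a subgraph of $\Gamma^*$. By hypothesis, some face of $\Gamma$ has at least one and at most $h$ of these edges. This contradicts Lemma \ref{tori}(1). Hence almost every $x$ is rigid. In the same way, Lemmas \ref{planar}(1) and \ref{tori}(2) show that almost every $x$ is regular. In particular the image of $a$ has non-empty interior.

By Lemma \ref{planar}(2), the set $\mathcal N$ of non-rigid points of $a^{-1}(\Al^E)\subset G^g$ is semialgebraic. As it has measure zero, $\dim\mathcal N<gn$. With $\mathbf w$ as in the proof of Lemma \ref{egorov}, the map $\mathbf w\circ a:G^g\to\mathbb R^m$ is polynomial. Consider its critical values, together with the values whose fiber meets $\mathcal N$ in dimension at least $gn-m$. They form a semialgebraic set of dimension less than $m$, which lies in the zero set of a nonzero polynomial $\mathcal Q$.

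Let $\mathcal P=\mathcal Q\circ\mathbf w$. It is nonzero because $\mathbf w$ is open on $\Al^E$. If $\mathcal P(\alpha)\neq0$, then $\alpha$ is a regular value of $a$, and $\mathcal N\cap F_\alpha$ has measure zero in the $(gn-m)$-dimensional manifold $F_\alpha$. Theorem \ref{main1}(2) now applies.
\end{proof}

\section{Asymptotics of the quantum $6j$-symbols}

For the tetrahedral graph, $\Gamma^*$ is the complete graph on four vertices. Theorem \ref{main2} therefore applies whenever $h\geqslant3$, that is, whenever $r\geqslant2$. It remains to show that if $h\geqslant5$, then almost every point of \emph{every} regular fiber is rigid.

\subsection{Conjugacy classes of small dimension}

A \emph{pseudo-reflection} is a unitary map $t$ such that $t-1$ has rank one. We call the image of $t-1$ its \emph{line}.

\begin{lemma}\label{small}
Let $h\geqslant5$, and suppose that $t\in G\smallsetminus Z$ satisfies $\dim\fz(t)^\perp\leqslant2r+2\ell(t)$. Then one of the following holds.
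\begin{enumerate}[(1)]
\item $G=\mathrm{SU}(r+1)$, $\ell(t)=1$, and $t$ is a scalar multiple of a pseudo-reflection.
\item $G=\mathrm{Spin}(2r+1)$, $\ell(t)=0$, $\dim\fz(t)^\perp=2r$, and the image of $t$ in $\mathrm{SO}(2r+1)$ is minus a reflection.
\end{enumerate}
\end{lemma}

\begin{proof}
The types with $h\geqslant5$ are $A_r$ and $D_r$ with $r\geqslant4$, $B_r$ and $C_r$ with $r\geqslant3$, and the exceptional types.

Suppose $\ell=\ell(t)\geqslant1$. The roots in the span of $\Phi(t)$ form a Levi subsystem of corank $\ell$. So $\frac12\dim\fz(t)^\perp$ is at least the complex dimension of a flag variety given by $\ell$ marked nodes of the Dynkin diagram. With one marked node, this dimension is at least $2r-1$ in types $B_r$ and $C_r$. It is at least $2r-2$ in type $D_r$ and for an inner node of $A_r$. It is at least $5,15,16,27,57$ in types $G_2,F_4,E_6,E_7,E_8$. All these numbers exceed $r+1$. With both end nodes of $A_r$ marked, the dimension is $2r-1>r+2$. Marking a further node raises the dimension by at least one. Thus the dimension exceeds $r+\ell$ unless a single end node of $A_r$ is marked, which is case (1).

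Suppose $\ell(t)=0$. Then $\Phi(t)$ is a proper subsystem obtained by deleting one node from the extended Dynkin diagram \cite{BdS}. There is none in type $A_r$. In types $C_r$ and $D_r$, we have $\dim\fz(t)^\perp=4p(r-p)\geqslant4r-4$ for some $0<p<r$. In types $G_2,F_4,E_6,E_7,E_8$ it is at least $6,16,40,64,112$. All these numbers exceed $2r$. In type $B_r$ it equals $2p(2r+1-2p)$ for some $2\leqslant p\leqslant r$, and the image of $t$ is an involution with $(-1)$-eigenspace of dimension $2p$. This number exceeds $2r$ unless $p=r$, which is case (2).
\end{proof}

\subsection{Proof of Theorem \ref{main3}}

\begin{lemma}\label{tetra}
Let $\Gamma$ be the tetrahedral graph and let $h\geqslant5$. For every regular value $\alpha\in\Al^6$, almost every point of $F_\alpha$ is rigid.
\end{lemma}

\begin{proof}
Suppose not. Then over some non-empty open subset of $F_\alpha$ there is a smooth family of solutions $(t_{ij})$ of \eqref{face}, not all central, along which the root systems of the centralizers are constant. We index edges by unordered pairs of faces. Put $\fz_{ij}=\fz(t_{ij})$ and $\ell=\max\ell(t_{ij})$.

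Let $\{i,j,p,p'\}=\{0,1,2,3\}$, and let $W=\ft_{ij}+\ft_{jp}+\ft_{jp'}$. For $\xi\in W^\perp$, the variation $x_j\exp(\epsilon\xi)$, with the other three points fixed, lies in the kernel of $da$. So it is tangent to $F_\alpha$. We estimate in two ways the rank of the linear map $\xi\mapsto t_{ij}^{-1}\dot t_{ij}$ on $W^\perp$.

The tori $T_{ip}$ and $T_{ip'}$ do not move under this variation. The equation \eqref{face} for the face $i$ expresses $t_{ij}$ in terms of $t_{ip}$ and $t_{ip'}$. Hence the rank is at most $\ell(t_{ip})+\ell(t_{ip'})\leqslant2\ell$.

On the other hand, with $c=x_i^{-1}x_j$, the torus $T_{ij}$ moves by conjugation by $\exp(\epsilon\eta)$, where $\eta\in\ft_{ij}^\perp$ solves $(\Ad_c^{-1}-1)\eta=\xi$. The component of $t_{ij}^{-1}\dot t_{ij}$ in $\fz_{ij}^\perp$ is $(\Ad_{t_{ij}}^{-1}-1)\eta$. Both $\Ad_c^{-1}-1$ and $\Ad_{t_{ij}}^{-1}-1$ preserve $\fz_{ij}$ and $\fz_{ij}^\perp$, and are invertible on the latter. So the rank is at least that of the orthogonal projection $W^\perp\to\fz_{ij}^\perp$. Comparing the two estimates gives
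\begin{equation}\label{rank}
\dim\fz_{ij}^\perp\leqslant2\ell+\dim(W\cap\fz_{ij}^\perp).
\end{equation}
Since $\ft_{ij}\subset\fz_{ij}$, the last term is at most $2r$. It is at most $r$ if $\ft_{jp}\subset\fz_{ij}$ as well.

Suppose first that $\ell\geqslant1$. Lemma \ref{small}, applied to an edge with $\ell(t_{ij})=\ell$, shows that $G=\mathrm{SU}(r+1)$ and $\ell=1$. Then every non-central $t_{ij}$ has $\ell(t_{ij})=1$, and by the same lemma it is a scalar multiple of a pseudo-reflection.

Consider a face $i$ with a non-central edge. Its equation says that a product of one, two or three pseudo-reflections is a scalar. This scalar is $1$, because $r+1>3$. If two pseudo-reflections $t$ and $t'$ have distinct lines, then $tt'-1$ has rank two. So the face has at least two non-central edges $ij$ and $ip$, and their lines coincide. This line is an eigenline of $x_i^{-1}x_j$ and of $x_i^{-1}x_p$, and hence also of $x_j^{-1}x_p$. Thus there is a nonzero $\zeta\in\ft_{ij}\cap\ft_{ip}\cap\ft_{jp}$. Placing $\pm\zeta$ on these three edges and $0$ on the others solves the equations of Lemma \ref{planar}(1). This contradicts the regularity of $\alpha$.

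Suppose now that $\ell=0$. By Lemma \ref{small}, $G=\mathrm{Spin}(2r+1)$ and every non-central $t_{ij}$ maps to minus a reflection. A product of one or three such matrices has the eigenvalue $-1$, since $2r+1>3$. So a face $j$ with a non-central edge $ij$ has exactly one other non-central edge $jp$, and $t_{jp}\in t_{ij}^{\pm1}Z$. Then $\ft_{jp}\subset\fz_{ij}$, and \eqref{rank} gives $2r\leqslant r$. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
The hypothesis on the tetrahedra says that $\alpha$ is a regular value. Almost every point of $F_\alpha$ is rigid, by Lemma \ref{tetra} if $h\geqslant5$ and by the proof of Theorem \ref{main2} if $h\in\{3,4\}$. Apply Theorem \ref{main1} with $g=3$ and $S=\emptyset$. Then $\kappa=-3r$, and \eqref{formula} is the stated formula. If $F_\alpha$ is non-empty, then $\mu_\alpha(F_\alpha)>0$, so the integral of $\tau_\alpha$ is positive by \eqref{coarea}. If $F_\alpha$ is empty, the rapid decay is Theorem \ref{main1}(1).
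\end{proof}

\begin{thebibliography}{99}

\bibitem{ACF} A. Alekseev, M. Christandl and T. C. Fraser, \emph{The tetrahedral Horn problem and asymptotics of $U(n)$ $6j$ symbols}, arXiv:2510.04877.

\bibitem{An} J. E. Andersen, \emph{Asymptotics of the Hilbert--Schmidt norm of curve operators in TQFT}, Lett. Math. Phys. 91 (2010).

\bibitem{BK} B. Bakalov and A. Kirillov Jr., \emph{Lectures on tensor categories and modular functors}, University Lecture Series 21, Amer. Math. Soc., 2001.

\bibitem{Be} R. Beals, \emph{Characterization of pseudodifferential operators and applications}, Duke Math. J. 44 (1977).

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{BdS} A. Borel and J. de Siebenthal, \emph{Les sous-groupes ferm\'es de rang maximum des groupes de Lie clos}, Comment. Math. Helv. 23 (1949).

\bibitem{CM} L. Charles and J. March\'e, \emph{Knot state asymptotics I, II}, Publ. Math. Inst. Hautes \'Etudes Sci. 121 (2015).

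\bibitem{De} R. Detcherry, \emph{Geometric quantization and semi-classical limits of pairings of TQFT vectors}, arXiv:1412.4333.

\bibitem{DG} J. J. Duistermaat and V. Guillemin, \emph{The spectrum of positive elliptic operators and periodic bicharacteristics}, Invent. Math. 29 (1975).

\bibitem{Go} W. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986).

\bibitem{JW} L. Jeffrey and J. Weitsman, \emph{Half density quantization of the moduli space of flat connections and Witten's semiclassical manifold invariants}, Topology 32 (1993).

\bibitem{Ki} A. Kirillov Jr., \emph{On an inner product in modular tensor categories}, J. Amer. Math. Soc. 9 (1996).

\bibitem{Ma} I. G. Macdonald, \emph{The volume of a compact Lie group}, Invent. Math. 56 (1980).

\bibitem{MP} J. March\'e and T. Paul, \emph{Toeplitz operators in TQFT via skein theory}, Trans. Amer. Math. Soc. 367 (2015).

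\bibitem{PR} G. Ponzano and T. Regge, \emph{Semiclassical limit of Racah coefficients}, in Spectroscopic and group theoretical methods in physics, North-Holland, 1968.

\bibitem{Ro} J. Roberts, \emph{Classical $6j$-symbols and the tetrahedron}, Geom. Topol. 3 (1999).

\bibitem{TW} Y. Taylor and C. Woodward, \emph{$6j$ symbols for $U_q(\mathfrak{sl}_2)$ and non-Euclidean tetrahedra}, Selecta Math. 11 (2005).

\bibitem{Tu2} V. Turaev, \emph{Skein quantization of Poisson algebras of loops on surfaces}, Ann. Sci. \'Ecole Norm. Sup. 24 (1991).

\bibitem{Tu} V. Turaev, \emph{Quantum invariants of knots and $3$-manifolds}, de Gruyter, 1994.

\bibitem{We} H. Wenzl, \emph{$C^*$ tensor categories from quantum groups}, J. Amer. Math. Soc. 11 (1998).

\bibitem{Wig} E. Wigner, \emph{Group theory and its application to the quantum mechanics of atomic spectra}, Academic Press, 1959.

\bibitem{Wit} E. Witten, \emph{Quantum field theory and the Jones polynomial}, Comm. Math. Phys. 121 (1989).

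\bibitem{Xu} F. Xu, \emph{Standard $\lambda$-lattices from quantum groups}, Invent. Math. 134 (1998).

\bibitem{Yo} Y. Yokota, \emph{Topological invariants of graphs in $3$-space}, Topology 35 (1996).

\end{thebibliography}

\end{document}
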